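# Independent Gaussian polynomials need not be unlinked: a disproof of the U-conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** The U-conjecture of Kagan, Linnik and Rao (1973) asserts that two independent polynomials in a standard Gaussian vector depend on disjoint sets of variables after an orthogonal change of coordinates. We disprove it with an explicit counterexample in every dimension $n\ge 10$. The proof integrates a first-order differential equation for Gaussian expectations along a segment of parameters, as in the holonomic gradient method of Koyama and Takemura. We also give a counterexample consisting of two homogeneous cubics. Both degrees are then as small as possible.

## 1. Introduction

Let $X$ be a standard Gaussian vector in $\mathbb R^n$. Two real polynomials $P,Q$ on $\mathbb R^n$ are *unlinked* if there is an orthogonal map $L$ such that $P\circ L$ and $Q\circ L$ depend on disjoint sets of coordinates. In that case $P(X)$ and $Q(X)$ are independent. The converse was posed by Kagan, Linnik and Rao [5].

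**U-conjecture.** *If $P(X)$ and $Q(X)$ are independent, then $P$ and $Q$ are unlinked.*

### Previous results

The case $n=2$ and several other special cases are treated in [5, Chapter 11]. The conjecture has since been proved for the following classes.

- Polynomials each lying in a single Wiener chaos, by Üstünel and Zakai [11] and Kallenberg [6].
- Symmetric convex functions, under an additional condition, by Bhandari and DasGupta [2].
- Nonnegative convex polynomials, one of which vanishes at the origin, by Bhandari and Basu [1].
- Square-integrable convex functions, one of which is real analytic and minimal at the origin, by Hargé [3].
- Polynomials of the form $\sum_k F_k^2$ with $F_k$ in the $k$-th Wiener chaos, by Malicet, Nourdin, Peccati and Poly [8].
- Symmetric quasi-convex polynomials, by Hong and Hu [4].

To our knowledge the general conjecture has remained open.

### New results

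We identify $\mathbb C$ with $\mathbb R^2$. Throughout, all real coordinates are independent $N(0,1)$ variables, and we use the same letter for a polynomial and for the random variable it defines.

**Theorem 1.** *On $\mathbb R^{10}$, with coordinates $x,z\in\mathbb R$ and $u,v,\xi,y\in\mathbb C$, put*

$$
A=|u|^2z+|v|^2(x-1)+\sqrt2\,\operatorname{Re}(uv\xi),
\qquad
B=z+\tfrac12|y|^2 .
$$

*Then $A^2$ and $B^2$ are independent and are not unlinked. The U-conjecture is false in every dimension $n\ge 10$.*

**Theorem 2.**

*(a) There are two homogeneous cubic polynomials on $\mathbb R^{37}$ that are independent and not unlinked.*

*(b) There are two homogeneous quartic polynomials on $\mathbb R^{34}$, each a sum of squares and even in every variable, that are independent and not unlinked.*

These polynomials are written out in Section 4. Part (b) shows that the convexity or quasi-convexity hypotheses of [1–4] cannot be dropped, even for nonnegative symmetric forms.

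Part (a) is optimal in degree, by the following elementary fact. We claim no novelty for it, but include a proof in Section 5.

**Proposition 3.** *If $P(X)$ and $Q(X)$ are independent and $\deg Q\le 2$, then $P$ and $Q$ are unlinked.*

Thus the conjecture holds in all dimensions for polynomials of degrees at most $d$ and $e$ if and only if $\min(d,e)\le2$.

### The idea

Koyama and Takemura [7] regard a Gaussian expectation as a function of the parameters of the Gaussian law. They convert differential operators on the integrand into differential operators in the parameters. They then evaluate the expectation by integrating the resulting first-order system along a segment that starts at a diagonal covariance matrix, where the expectation factorizes. In mean and covariance coordinates, the basic equation is that of Plackett [9] and Price [10].

Our construction resembles this procedure and uses the same basic equation. Choose the parameters of a bivariate Gaussian law uniformly at random on such a segment, and add exponential noise to one coordinate. The noise acts on even test functions through a first-order operator, and we choose the segment so that this operator becomes differentiation along it. The average over the segment then reduces to two boundary terms. One factorizes because the covariance there is diagonal, and the other vanishes by parity. Both the uniform parameter and the exponential noise can be produced by polynomials in Gaussian variables.

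For Theorem 2 we keep the exponential noise and the parity cancellation, and replace the integration by a partial fraction identity.

## 2. Two preliminary facts

Unlinked polynomials satisfy

$$
\nabla P\cdot\nabla Q\equiv0. \tag{1}
$$

Indeed, this is clear for polynomials in disjoint sets of variables, and it is invariant under orthogonal maps. All our examples violate (1). They therefore remain counterexamples when unused coordinates are added.

We prove independence by symmetrization.

**Lemma 4.** *Let $Y\in\mathbb R^k$ and $Y'\in\mathbb R^l$ be random vectors with joint characteristic function $\varphi(s,t)$. Let $G\subset O(k)$ and $G'\subset O(l)$ be finite groups. Suppose that*

$$
\bar\varphi(s,t)=\frac1{|G||G'|}\sum_{\sigma\in G,\ \sigma'\in G'}\varphi(\sigma s,\sigma' t)
$$

*is the product of a function of $s$ and a function of $t$. Then every $G$-invariant Borel function of $Y$ is independent of every $G'$-invariant Borel function of $Y'$.*

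*Proof.* Choose $\sigma\in G$ and $\sigma'\in G'$ uniformly, independently of each other and of $(Y,Y')$. Then $\bar\varphi$ is the characteristic function of $(\sigma Y,\sigma'Y')$. Since it is a product and $\bar\varphi(0,0)=1$, we have $\bar\varphi(s,t)=\bar\varphi(s,0)\bar\varphi(0,t)$. Hence $\sigma Y$ and $\sigma'Y'$ are independent. Invariant functions take the same values at $\sigma Y,\sigma'Y'$ as at $Y,Y'$. ∎

For $k=l=1$ and $G=G'=\{\pm1\}$, we have $\bar\varphi(s,t)=\mathbb E[\cos(sY)\cos(tY')]$. If this factorizes, then $|Y|$ and $|Y'|$ are independent.

## 3. Proof of Theorem 1

### Step 1. A uniform point on a segment of Gaussian laws

Put

$$
D=|u|^2+|v|^2,\qquad R=\frac{|u|^2}{D},\qquad E=\tfrac12|y|^2,\qquad A_0=\frac AD .
$$

The variables $|u|^2$ and $|v|^2$ are independent exponentials with the same mean. Hence $R$ is uniform on $[0,1]$ and independent of $D$. The variable $E$ is exponential with mean $1$ and is independent of $(x,z,u,v,\xi)$. We have

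$$
A_0=Rz+(1-R)(x-1)+\frac{\sqrt2}{D}\operatorname{Re}(uv\xi),
\qquad B=z+E .
$$

Condition on $(u,v)$. The last term of $A_0$ is then centered Gaussian with variance $2|u|^2|v|^2/D^2=2R(1-R)$, and it is independent of $(x,z)$. Since $R^2+(1-R)^2+2R(1-R)=1$, the conditional law of $(A_0,z)$ is

$$
N\left(\begin{pmatrix}R-1\\0\end{pmatrix},
\begin{pmatrix}1&R\\R&1\end{pmatrix}\right). \tag{2}
$$

In particular, the conditional law of $(A_0,B)$ given $(u,v)$ depends only on $R$. Therefore

$$
(A_0,B)\ \text{ is independent of }\ D. \tag{3}
$$

### Step 2. The noise as a differential operator

Fix real numbers $s\ne0$ and $t$, and define

$$
F(a)=\frac{\sin(sa)}s,\qquad w(b)=\frac{\cos(tb)}{1+t^2}.
$$

Thus $F$ is odd, $w$ is even, and $F'(a)=\cos(sa)$. For every real $b$,

$$
\mathbb E\cos\big(t(b+E)\big)
=\operatorname{Re}\frac{e^{itb}}{1-it}
=\frac{\cos(tb)-t\sin(tb)}{1+t^2}
=w(b)+w'(b). \tag{4}
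$$

### Step 3. Differential equations in the parameters

For $r\in[0,1]$, let $(S,T)$ under $\mathbb E_r$ be a centered Gaussian pair with unit variances and covariance $r$. Define

$$
K(r,m)=\mathbb E_r\big[F(S+m)\,w(T)\big].
$$

Then

$$
\partial_mK=\mathbb E_r\big[F'(S+m)\,w(T)\big],
\qquad
\partial_rK=\mathbb E_r\big[F'(S+m)\,w'(T)\big]. \tag{5}
$$

The second identity is the Plackett–Price equation. Here both identities can be checked directly. The Gaussian characteristic function gives

$$
\begin{aligned}
\mathbb E_r[\cos(sS)\cos(tT)]&=e^{-(s^2+t^2)/2}\cosh(rst),\\
\mathbb E_r[\sin(sS)\sin(tT)]&=e^{-(s^2+t^2)/2}\sinh(rst),
\end{aligned}
$$

and the mixed sine–cosine expectations vanish by symmetry. With $c=e^{-(s^2+t^2)/2}/(1+t^2)$, the addition formulas give

$$
\begin{aligned}
K(r,m)&=c\,s^{-1}\sin(sm)\cosh(rst),\\
\mathbb E_r[F'(S+m)w(T)]&=c\cos(sm)\cosh(rst),\\
\mathbb E_r[F'(S+m)w'(T)]&=c\,t\sin(sm)\sinh(rst).
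\end{aligned}
$$

This proves (5), and shows that $K$ is smooth up to $r=1$.

### Step 4. Integration along the segment

By (2), (4) and (5),

$$
\begin{aligned}
\mathbb E[\cos(sA_0)\cos(tB)]
&=\int_0^1\mathbb E_r\big[F'(S+r-1)\,(w+w')(T)\big]\,dr\\
&=\int_0^1\frac{d}{dr}\big[K(r,r-1)\big]\,dr\\
&=K(1,0)-K(0,-1).
\end{aligned}
$$

We have $K(1,0)=0$ and $K(0,-1)=-c\,s^{-1}\sin s$. Hence

$$
\mathbb E[\cos(sA_0)\cos(tB)]
=\left(e^{-s^2/2}\,\frac{\sin s}{s}\right)
\left(\frac{e^{-t^2/2}}{1+t^2}\right).
$$

This identity extends to $s=0$ by continuity. By Lemma 4, $|A_0|$ and $|B|$ are independent. Together with (3), this shows that $D$, $|A_0|$ and $|B|$ are mutually independent. Therefore $A^2=D^2A_0^2$ is independent of $B^2$.

Finally, $z$ is the only coordinate that occurs in both $A$ and $B$, so

$$
\nabla(A^2)\cdot\nabla(B^2)=4AB\,\partial_zA\,\partial_zB=4AB|u|^2\not\equiv0 .
$$

By (1), $A^2$ and $B^2$ are not unlinked in $\mathbb R^n$ for any $n\ge10$. ∎

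*A check.* The lowest-order cancellation can be seen directly from (2):

$$
\operatorname{Cov}(A_0^2,B^2)
=\operatorname{Cov}(A_0^2,z^2)+2\,\mathbb E[A_0^2z]
=2\,\mathbb E R^2-4\,\mathbb E[R(1-R)]
=\tfrac23-\tfrac23=0 .
$$

## 4. Proof of Theorem 2

### The polynomials

Write a point of $\mathbb R^{34}$ as $(\zeta_1,\dots,\zeta_{17})$ with $\zeta_j\in\mathbb R^2$, and put $E_j=\frac12|\zeta_j|^2$. The $E_j$ are independent exponential variables with mean $1$. Let $\lambda=1/\sqrt2$, and define three quadratic forms:

$$
\begin{aligned}
W&=E_1-E_2+(1+\sqrt2)E_3+(1-\sqrt2)E_4,\\[3pt]
V_1&=E_1+\lambda E_5-\lambda E_6-(1+\lambda)E_7-(1-\lambda)E_8+\tfrac12E_9\\
&\qquad+\tfrac12(-E_{15}+E_{16}-E_{17}),\\[3pt]
V_2&=E_2+(1+\lambda)E_{10}+(1-\lambda)E_{11}-(1+\lambda)E_{12}-(1-\lambda)E_{13}+\tfrac12E_{14}\\
&\qquad+\tfrac12(-E_{15}-E_{16}+E_{17}).
\end{aligned}
$$

The quartics in (b) are

$$
V_1^2+V_2^2\qquad\text{and}\qquad W^2 .
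$$

With three further real coordinates $g_1,g_2,g_3$, the cubics in (a) are

$$
P=g_1V_1+g_2V_2,\qquad Q=g_3W .
$$

### Step 1. The joint transform

In this section $x,y,t$ denote purely imaginary numbers. Thus

$$
H(x,y,t)=\mathbb E\exp(xV_1+yV_2+tW)
$$

is the joint characteristic function. Every denominator below is a product of factors with nonzero real part, so none vanishes.

Define

$$
\rho(t)=1+2t-t^2,\qquad
a(x)=1-\frac{x^2}2,\qquad
b(x)=1-2x+\frac{x^2}2,
$$

$$
h(x)=b(-x)\Big(1-\frac x2\Big),\qquad
\Delta(x,y)=\prod_{\varepsilon,\varepsilon'\in\{\pm1\}}
\Big(1-\frac{\varepsilon x+\varepsilon'y}2\Big),
$$

and put

$$
k_1=\frac1{ah},\qquad k_2=\frac1{bh}.
$$

We need two algebraic facts. First, by direct expansion,

$$
\rho(1-x)=2a(x),\qquad \rho(y-1)=-2b(y). \tag{6}
$$

Second, $a(y)-b(y)=2y(1-y/2)$ and $a$ is even, so

$$
k_2(y)-k_1(y)=\frac{2y}{a(y)\,b(y)\,b(-y)}
\quad\text{is an odd function of }y. \tag{7}
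$$

Since $\mathbb E e^{\theta E_j}=1/(1-\theta)$ for imaginary $\theta$, the function $1/H$ is the product of the following factors.

| Variables | Factor of $1/H$ |
|---|---|
| $E_1,E_2$ | $(1-x-t)(1-y+t)$ |
| $E_3,E_4$ | $1-2t-t^2=\rho(-t)$ |
| $E_5,E_6$ | $a(x)$ |
| $E_7,E_8,E_9$ | $h(x)$ |
| $E_{10},E_{11}$ | $b(y)$ |
| $E_{12},E_{13},E_{14}$ | $h(y)$ |
| $E_{15},E_{16},E_{17}$ | $2\Delta(x,y)/(2-x-y)$ |

Using $2-x-y=(1-x-t)+(1-y+t)$, we obtain

$$
2\Delta(x,y)\rho(t)\rho(-t)\,H
=k_1(x)k_2(y)\left[\frac{\rho(t)}{1-x-t}+\frac{\rho(t)}{1-y+t}\right]. \tag{8}
$$

### Step 2. Partial fractions

For any $p$ we have $\rho(t)-\rho(p)=(t-p)(2-t-p)$. Taking $p=1-x$ and then $p=y-1$, and using (6), gives

$$
\frac{\rho(t)}{1-x-t}=\frac{2a(x)}{1-x-t}+t-1-x,
\qquad
\frac{\rho(t)}{1-y+t}=-\frac{2b(y)}{1-y+t}+3-y-t .
$$

Since $ak_1=bk_2=1/h$, the right side of (8) equals

$$
(2-x-y)k_1(x)k_2(y)
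+\frac{2k_2(y)}{h(x)(1-x-t)}
-\frac{2k_1(x)}{h(y)(1-y+t)}. \tag{9}
$$

### Step 3. Averaging

Let $G$ be the group of the eight signed permutations of $(x,y)$, and let $G'=\{\pm1\}$ act on $t$. We average (8) over $G\times G'$. The factor $2\Delta(x,y)\rho(t)\rho(-t)$ is invariant.

The average of a function is unchanged if the function is first composed with an element of the group. We may therefore apply $(x,y,t)\mapsto(y,x,-t)$ to the last term of (9). The last two terms then add up to

$$
\frac{2\big(k_2(y)-k_1(y)\big)}{h(x)(1-x-t)} .
$$

By (7), this changes sign under $(x,y,t)\mapsto(x,-y,t)$. Its average is therefore zero.

Let $M(x,y)$ be the $G$-average of the first term of (9). The average of $H$ is then

$$
\bar H(x,y,t)=\frac{M(x,y)}{2\Delta(x,y)}\cdot\frac1{\rho(t)\rho(-t)} .
$$

This is a function of $(x,y)$ times a function of $t$. By Lemma 4, $V_1^2+V_2^2$ and $W^2$ are independent.

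### Step 4. Conclusion

We have $\nabla E_i\cdot\nabla E_j=2E_i\delta_{ij}$. Hence $\nabla V_1\cdot\nabla W=2E_1$ and $\nabla V_2\cdot\nabla W=-2E_2$, and

$$
\nabla(V_1^2+V_2^2)\cdot\nabla(W^2)=8W(V_1E_1-V_2E_2)\not\equiv0 .
$$

Both quartics are homogeneous sums of squares and are even in every coordinate. This proves (b).

For the cubics, integrating over $g_1,g_2,g_3$ gives, for real $\alpha,\beta$,

$$
\mathbb E\,e^{i\alpha P+i\beta Q}
=\mathbb E\Big[e^{-\alpha^2(V_1^2+V_2^2)/2}\;e^{-\beta^2W^2/2}\Big].
$$

By (b), the right side equals $\mathbb E e^{i\alpha P}\,\mathbb E e^{i\beta Q}$. So $P$ and $Q$ are independent. On the other hand,

$$
\nabla P\cdot\nabla Q=2g_3(g_1E_1-g_2E_2)\not\equiv0 ,
$$

so they are not unlinked. This proves (a). ∎

## 5. Proof of Proposition 3

Diagonalize the quadratic part of $Q$, and then rotate inside its kernel. We may thus assume

$$
Q=Q(0)+\sum_{i\in I}\big(\tfrac12\lambda_ix_i^2+b_ix_i\big),
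$$

where $(\lambda_i,b_i)\ne(0,0)$ for all $i\in I$, and $\lambda_i=0$ for at most one $i\in I$. Let $J$ be the set of $i\in I$ such that $x_i$ occurs in $P$. It suffices to show that $J$ is empty. Suppose that it is not.

Consider real $t$ in the open interval $\mathcal T=\{t: t\lambda_i<1\text{ for all }i\in J\}$. For $i\in J$ put

$$
\sigma_i^2=\frac1{1-t\lambda_i},\qquad m_i=tb_i\sigma_i^2,
$$

and for $i\notin J$ put $\sigma_i=1$ and $m_i=0$. Define

$$
\Psi(t)=\mathbb E\,P(m_1+\sigma_1X_1,\dots,m_n+\sigma_nX_n)^2 .
$$

For small $t$, completing the square and then using independence gives

$$
\Psi(t)=\frac{\mathbb E[P(X)^2e^{tQ(X)}]}{\mathbb E\,e^{tQ(X)}}=\mathbb E\,P(X)^2 .
$$

The function $\Psi$ is a polynomial in the $m_i$ and $\sigma_i^2$, hence rational in $t$. It is therefore constant on $\mathcal T$.

*Case 1: $\lambda_i\neq0$ for some $i\in J$.* Choose $j\in J$ with $|\lambda_j|$ maximal. Choose a nonzero term $c_\alpha x^\alpha$ of $P$ with $\alpha_j\ge1$ whose exponent is maximal in the coordinatewise order. In the Hermite expansion of $P(m_1+\sigma_1X_1,\dots,m_n+\sigma_nX_n)$, the monic Hermite polynomial of index $\alpha$ has coefficient $c_\alpha\prod_i\sigma_i^{\alpha_i}$. By orthogonality,

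$$
\Psi(t)\ge c_\alpha^2\,\alpha!\,\prod_i\sigma_i^{2\alpha_i}.
$$

Let $t$ move from $0$ towards $1/\lambda_j$. Then $t$ stays in $\mathcal T$, every $\sigma_i^2$ is at least $1/2$, and $\sigma_j\to\infty$. Hence $\Psi(t)\to\infty$, a contradiction.

*Case 2: $\lambda_i=0$ for all $i\in J$.* Then $J=\{j\}$ for some $j$ with $b_j\ne0$, and $\Psi(t)=\mathbb E\,P(X+tb_je_j)^2$. This is a polynomial in $t$ of degree $2\deg_{x_j}P>0$, again a contradiction. ∎

## 6. Concluding remarks

The cubics of Theorem 2 lie in the sum of the first and third Wiener chaoses. So the unlinking theorem for single chaoses [6, 11] already fails for sums of two chaoses.

We have determined the least degrees of a counterexample, but not the least dimension. By [5] and Theorem 1, it lies between $3$ and $10$.
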